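\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title[Loops of diffeomorphisms of $S^2\times S^2$]{An anti-linear symmetry in gauge theory and loops of diffeomorphisms of $S^2\times S^2$}
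\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adachi studied families of homology tori through a determinant line bundle in Seiberg--Witten theory. Its degree is odd, and this forces an anti-linear symmetry of the bundle to be non-trivial.

We give a similar parity argument on the Picard torus of $S^1\times S^3_0(K)$, for an amphichiral fibered knot $K$, and carry the outcome through two surgeries along circles. We prove that the fundamental group of $\Diff(S^2\times S^2)$ has a free abelian summand of infinite rank.

It follows that the space of positive scalar curvature metrics on $S^2\times S^2$, and the space of symplectic forms isotopic to the standard one, have infinitely generated fundamental groups.
\end{abstract}

\maketitle

\section{Introduction}

Families of Seiberg--Witten equations show that diffeomorphism groups of 4-manifolds can be much larger than their higher-dimensional counterparts. For a closed simply-connected manifold of even dimension at least 6, the homotopy groups of the diffeomorphism group are finitely generated \cite{BKK}. In dimension 4, Ruberman \cite{Rub99} found infinitely generated groups of exotic diffeomorphisms, and Baraglia \cite{Bar23} proved that $\pi_1\Diff(K3)$ is infinitely generated. J.~Lin \cite{Lin} and Auckly--Ruberman \cite{AR} obtained many further examples. See \cite{Konno} for a survey.

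These examples are built from simply-connected manifolds with non-zero Seiberg--Witten invariants, and they are considerably larger than $S^2\times S^2$. For the basic manifolds $S^4$, $\mathbb{CP}^2$ and $S^2\times S^2$, the known results are of a different kind. Watanabe \cite{Wat} found non-trivial rational homotopy classes in $\Diff(S^4)$, and Lin--Xie \cite{LX} extended his method to other 4-manifolds. Kang--Park--Taniguchi \cite{KPT} recently found an exotic diffeomorphism of $S^4$. Each of these results detects a finitely generated group in a given degree. Lin--Mukherjee \cite{LM} proved vanishing theorems for the families Bauer--Furuta invariant of the spin structure of $S^2\times S^2$.

To our knowledge, it has remained open whether the homotopy groups of the diffeomorphism group are finitely generated for any of the three manifolds. In this paper we answer the question negatively for $S^2\times S^2$.

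One step of our proof resembles Adachi's work on homology tori \cite{Ada}. He considers the Seiberg--Witten map over the Picard torus and takes the determinant line bundle of its $K$-theoretic degree. Charge conjugation acts anti-linearly on this bundle, and the parity of the degree determines the type of the action \cite[Proposition 5.2]{Ada}. In his setting the bundle lives on a 2-sphere and the action covers the antipodal map. We give a similar parity argument for an action that covers a reflection of a 2-dimensional Picard torus.

\subsection{Main results}

Throughout the paper we write
\[
X=S^2\times S^2,\qquad S=S^2\times\{\mathrm{pt}\},
\]
and $x\in H^2(X;\Z)$ is the class with $x^2=0$ and $\langle x,[S]\rangle=1$. Let $\Z^\infty$ be the free abelian group of countably infinite rank.

\begin{theorem}\label{thm:main}
The group $\pi_1\Diff(S^2\times S^2)$ has a direct summand isomorphic to $\Z^\infty$.
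\end{theorem}

The theorem has consequences for two spaces of geometric structures.

\begin{corollary}\label{cor:main}
The fundamental group of each of the following spaces surjects onto $\Z^\infty$:
\begin{enumerate}
\item the space of positive scalar curvature metrics on $S^2\times S^2$, based at the product of the round metrics;
\item the space of symplectic forms on $S^2\times S^2$ that are isotopic to the product form with equal areas.
\end{enumerate}
\end{corollary}

Both statements are deduced from a more precise one. A loop of diffeomorphisms defines an $X$-bundle over $S^2$. For $k\geq1$, the spin$^c$ structure with first Chern class $2kx$ has a moduli space of expected dimension $-2$, and the unperturbed equations have no reducible solution. Counting solutions over $S^2$ therefore gives a homomorphism
\[
\SW_k\colon\pi_1\Diff(X)\to\Z .
\]

\begin{theorem}\label{thm:SW}
The homomorphisms $\SW_k$ have the following properties.
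\begin{enumerate}
\item On any given loop, only finitely many of them are non-zero.
\item They all vanish on loops that fix a neighborhood of $S$ pointwise.
\item For every sufficiently large odd $k$, the homomorphism $\SW_k$ takes an odd value.
\end{enumerate}
\end{theorem}

The main content is (3). By (2), our loops do not come from $\Diff_\partial(D^4)$, so they are independent of Watanabe's. We do not determine their images in the homeomorphism group, and our method does not apply to $S^4$ or $\mathbb{CP}^2$.

\subsection{Outline of the proof}

We pass through three manifolds with $b^+=1$,
\[
N=S^1\times S^3_0(K),\qquad Z=(S^1\times S^3)\#X,\qquad X .
\]
Their first Betti numbers are $2$, $1$ and $0$, and each is obtained from the previous one by surgery along a circle. A surgery imposes one condition on the holonomy of a solution. We compensate for it by adding one parameter to the family.

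For a fibered knot $K$, the manifold $N$ is symplectic and has an odd number of solutions. If $K$ is the sum of a knot and its mirror image, then $N$ has a diffeomorphism which reverses the canonical class. Combined with charge conjugation, it gives an anti-linear symmetry of the equations. The first circle has two framings, and the parity argument shows that for exactly one of them the induced diffeomorphism has an odd 1-parameter invariant. A theorem of Akbulut and Tange identifies the surgered manifold with $Z$. Comparing with a standard reflection, as in Ruberman's construction \cite{Rub98}, we get a homologically trivial diffeomorphism $\alpha$ of $Z$ with odd invariant.

For the second parameter we swing the second circle once over $S$. This makes the holonomy wind $k$ times, although the resulting loop of surgered manifolds is trivial. The commutator of this motion with $\alpha$ gives a family over $S^2$. The use of a commutator to raise the degree is modelled on Auckly--Ruberman \cite{AR}. Here the two motions commute only up to an error supported in a ball, which we control by a theorem of Gay and Hartman.

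\subsection{Organization of the paper}

Section \ref{sec:count} sets up the invariants and states the surgery formula. Section \ref{sec:diffeo} constructs the diffeomorphism $\alpha$, and Section \ref{sec:family} constructs the family over $S^2$. The main theorems are proved in Section \ref{sec:proof}. Appendix \ref{app} contains the proof of the surgery formula.

\section{Seiberg--Witten invariants of families with $b^+=1$}\label{sec:count}

We need families in which the spin$^c$ structure is preserved only up to charge conjugation. In this section we describe their invariants. For the general theory of families, see \cite{Rub98,LL}.

\subsection{Admissible families}

\begin{definition}
Let $M$ be a closed connected oriented 4-manifold with $b^+=b^-=1$ and with $H_1(M;\Z)$ torsion-free. Let $c\in H^2(M;\Z)$ be a non-zero characteristic class with $c^2=0$. An \emph{admissible family} is a smooth oriented $M$-bundle $\MM\to B$ over a compact manifold, whose monodromy preserves $c$ up to sign.
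\end{definition}

The class $c$ determines a spin$^c$ structure up to isomorphism. Given a metric $g$ and a self-dual form $\eta$, the Seiberg--Witten equations are
\[
F^+_{A^t}=q(\phi)+i\eta,\qquad D_A\phi=0,
\]
where $A^t$ is the induced connection on the determinant line bundle. Since $c^2=0$, every connection satisfies
\begin{equation}\label{eq:F}
\|F_{A^t}\|_{L^2}^2=2\|F^+_{A^t}\|_{L^2}^2 .
\end{equation}
For the same reason, the self-dual part $c^+$ of the harmonic representative of $c$ is non-zero for every metric. We call $(g,\eta)$ a \emph{parameter} if $\|\eta\|_{L^2}<2\pi\|c^+\|_{L^2}$. Parameters form a contractible space, and they admit no reducible solutions.

Charge conjugation is an anti-linear isomorphism between the spinor bundles of $c$ and $-c$. It identifies the solutions for $(c,g,\eta)$ with those for $(-c,g,-\eta)$. For a family, we choose parameters over the double cover of $B$ on which the sign of $c$ is defined, in such a way that the deck transformation changes the sign of $\eta$. Dividing by charge conjugation, we obtain a compact moduli space $\cM(\MM)\to B$. For generic parameters it is a manifold with
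\[
\dim\cM(\MM)=\dim B+b_1(M)-2 .
\]

Suppose that this dimension is zero and that there are no solutions over $\partial B$. We put
\[
n(\MM)=\#\cM(\MM)\in\Z/2 .
\]
This number is invariant under deformations of the parameters which create no solutions over $\partial B$. When $M=X$ and $B$ is a sphere or a disk, an orientation of $H^+(X)$ orients the moduli space, and the count lifts to an integer. For $B=S^2$ and $c=2kx$, this integer is $\SW_k$.

\subsection{Vanishing results}

Let $s$ be the scalar curvature, and let $s_-=\max(-s,0)$. Integrating the Weitzenb\"ock formula bounds $\|\phi\|_{L^4}^4$ by a multiple of $\|s_-\|_{L^2}^2+\|\eta\|_{L^2}^2$. By \eqref{eq:F}, there is a universal constant $C_0$ such that every solution satisfies
\begin{equation}\label{eq:energy}
\|F_{A^t}\|_{L^2}^2\leq C_0\left(\|s_-\|_{L^2}^2+\|\eta\|_{L^2}^2\right).
\end{equation}

\begin{lemma}\label{lem:large}
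Fix an $X$-bundle over a sphere or a disk, with a family of metrics and with $\eta=0$. Then there are no solutions for $c=2kx$ when $k$ is sufficiently large.
\end{lemma}

\begin{proof}
The right side of \eqref{eq:energy} is bounded. The left side is at least $(4\pi k)^2\|x^+\|_{L^2}^2$, and $\|x^+\|_{L^2}$ has a positive lower bound on the compact base.
\end{proof}

The next lemma is the adjunction argument of \cite{KM}; compare \cite{Bar24} for families. Suppose that $\MM$ contains a subbundle with fiber $S^2\times D^2$ and structure group in $O(3)\times O(2)$, and that $\langle c,[S^2]\rangle\neq0$. We say that a parameter is \emph{stretched} if $\eta=0$ and the boundary of $S^2\times D^2$ has a collar isometric to $S^2\times S^1\times[0,L]$ with
\[
\pi L>C_0\|s_-\|_{L^2}^2 .
\]
Here $S^2$ is the unit sphere and $S^1$ has length 1.

\begin{lemma}\label{lem:stretch}
A stretched parameter admits no solutions. A family of stretched parameters over $\partial B$ extends to a family of stretched parameters over $B$. Any two such families over a closed base are homotopic through stretched parameters.
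\end{lemma}

\begin{proof}
The integral of $iF_{A^t}$ over each sphere in the collar has absolute value at least $2\pi$. The Cauchy--Schwarz inequality gives $\|F_{A^t}\|_{L^2}^2\geq\pi L$, which contradicts \eqref{eq:energy}.

To extend a family, first extend the metrics with some product collar. Then lengthen the collar away from $\partial B$, which does not change $\|s_-\|_{L^2}$. The last statement is the case of a cylinder.
\end{proof}

\subsection{Surgery along a circle}

Let $e\colon S^1\times D^3\to M$ be an embedding whose core $\gamma$ is primitive in $H_1(M;\Z)$. Let $W$ be the complement of the interior of its image, and put
\[
M_e=W\cup(D^2\times S^2).
\]
We have $H_1(M_e)=H_1(M)/\langle\gamma\rangle$. The restriction maps from $H^2(M)$ and $H^2(M_e)$ to $H^2(W)$ are isomorphisms, so $c$ defines a class on $M_e$.

Exactly one spin structure on $S^1\times D^3$ has a restriction to the boundary that extends over $D^2\times S^2$. Near $\gamma$, a spin$^c$ connection $A$ is the tensor product of its spin connection with a $U(1)$ connection. We denote the holonomy of the latter along $\gamma$ by
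\[
\hol_e(A)\in U(1).
\]
It is gauge invariant. Charge conjugation replaces it by its complex conjugate, and passing to the other framing of $\gamma$ multiplies it by $-1$.

\begin{proposition}\label{prop:surgery}
Let $\MM\to B$ be an admissible family with $\dim B+b_1(M)=3$. Let $e\colon B\times S^1\times D^3\to\MM$ be a fiberwise embedding with primitive core, and let $\MM_e$ be the surgered family. If $\partial B\neq\emptyset$, assume that over $\partial B$ there is a subbundle $S^2\times D^2$ as above which is disjoint from $e$, and use stretched parameters over $\partial B$ for both families. Then
\[
n(\MM_e)=\#\left(\cM(\MM)\cap\hol_e^{-1}(1)\right)\in\Z/2,
\]
where the right side is a mod 2 intersection number.
\end{proposition}

Surgery formulas of this kind are due to Ozsv\'ath--Szab\'o \cite{OS} for a single manifold and to Qiu \cite{Qiu} for families. We need a version with $b^+=1$ which allows boundary and charge conjugation, so we give a proof in Appendix \ref{app}.

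\section{Construction of a diffeomorphism}\label{sec:diffeo}

Let $Z=(S^1\times S^3)\#X$, with the connected sum taken away from $S$. Let $f$ be an orientation-preserving diffeomorphism of $Z$ with $f^*x=\pm x$. Its mapping torus is an admissible family for $c=2kx$, and we denote the value of $n$ on it by
\[
\nu_k(f)\in\Z/2 .
\]
A generic parameter on a single copy of $Z$ has no solutions. We can therefore concatenate paths of parameters, which shows that $\nu_k$ is a homomorphism on isotopy classes. This section establishes the following result.

\begin{proposition}\label{prop:alpha}
For each odd $k\geq1$ there is a diffeomorphism $\alpha$ of $Z$ which acts trivially on homology, preserves each of the two spin structures, and satisfies $\nu_k(\alpha)=1$.
\end{proposition}

Let $J$ be the $(2,k+2)$ torus knot, and let $K=J\#\bar J$ be its sum with its mirror image. This is a fibered knot of genus $k+1$. Let $\mu\subset S^3_0(K)$ be the core of the surgery solid torus, and put
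\[
N=S^1\times S^3_0(K),\qquad\gamma=\{0\}\times\mu,\qquad S^1=\R/\Z .
\]
Then $N$ is spin, $H_1(N;\Z)=\Z^2$, and $b^+(N)=b^-(N)=1$.

The manifold $N$ is a surface bundle over the torus with section $S^1\times\mu$. By Thurston's construction it has a symplectic form $\omega$ for which the section is symplectic. The canonical class is
\[
c=2k\,\PD[S^1\times\mu].
\]

\begin{lemma}\label{lem:Taubes}
For this class we have $n(N)=1$.
\end{lemma}

\begin{proof}
By Taubes \cite{Tau94}, the count is $\pm1$ when the equations are perturbed by a large multiple of $\omega$. Since $c\cdot[\omega]>0$, this perturbation is on the same side of the wall as the zero perturbation.
\end{proof}

Reflection in the connected-sum sphere is an orientation-reversing involution of $(S^3,K)$. It preserves the direction of the meridian and reverses that of the longitude. Hence it induces an involution $\rho$ of $S^3_0(K)$, given on the surgery solid torus $S^1\times D^2$ by $(\theta,z)\mapsto(\theta,\bar z)$. Define
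\[
r\colon N\to N,\qquad r(t,y)=(-t,\rho(y)).
\]
This map preserves the orientation and satisfies $r^*c=-c$. On a tubular neighborhood of $\gamma$ it is a constant rotation of the normal 3-disk. After an isotopy we may assume that $r$ is the identity near $\gamma$.

There are framings of $\mu$ for which surgery on $\mu$ gives $S^3$ and $S^3_{-1}(K)$, respectively. They differ by one twist. Adding the direction of $t$, we obtain the two framings $e_0$ and $e_1$ of $\gamma$. Extending $r$ by the identity gives diffeomorphisms $r_j$ of $N_{e_j}$. Let $n_j\in\Z/2$ be the value of $n$ on the mapping torus of $r_j$.

\begin{lemma}\label{lem:parity}
We have $n_0+n_1=1$.
\end{lemma}

\begin{proof}
Let $\cM$ be the moduli space of the mapping torus of $r$. It is a closed 1-manifold, and the projection $\cM\to S^1$ has odd degree by Lemma \ref{lem:Taubes}.

The monodromy of the family of equations is the composition of $r^*$ with charge conjugation. Since $r$ is the identity near $\gamma$, this monodromy replaces $\hol_{e_0}$ by its complex conjugate. Thus $\operatorname{Im}\hol_{e_0}$ is a section of the pullback to $\cM$ of the M\"obius bundle over $S^1$. Generically, it therefore has an odd number of zeros.

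The zeros are the solutions with $\hol_{e_0}=1$ and those with $\hol_{e_1}=-\hol_{e_0}=1$. By Proposition \ref{prop:surgery}, their numbers are $n_0$ and $n_1$ modulo 2.
\end{proof}

\begin{remark}
In the language of \cite{Ada}, the solutions form a divisor in the Picard torus of $N$, which represents the determinant line bundle of the $K$-theoretic invariant. This bundle has odd degree. The anti-linear symmetry above covers a reflection of the torus, and the two fixed circles are the Picard tori of $N_{e_0}$ and $N_{e_1}$. Lemma \ref{lem:parity} says that the symmetry is non-trivial over exactly one of them. The proof uses only the divisor.
\end{remark}

To identify the surgered manifolds we use the following theorem. Akbulut \cite{Akb} proved it for the trefoil.

\begin{theorem}[Tange \cite{Tange}]\label{thm:Tange}
Let $K$ be any knot in $S^3$. Perform surgery on $S^1\times S^3_{-1}(K)$ along a meridian of $K$ in $\{0\}\times S^3_{-1}(K)$, with the framing that gives a spin manifold. The result is diffeomorphic to $(S^1\times S^3)\#(S^2\times S^2)$.
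\end{theorem}

\begin{lemma}\label{lem:standard}
Both $N_{e_0}$ and $N_{e_1}$ are diffeomorphic to $Z$.
\end{lemma}

\begin{proof}
Both manifolds are spin, because $N$ is spin and $\gamma$ is non-zero in $H_1(N;\Z/2)$.

Let $V_j$ be the cobordism obtained by attaching a 2-handle to $[0,1]\times S^3_0(K)$ along $\mu$, with the framing used to define $e_j$. Then $N_{e_j}$ is the double of $V_j$. Turning $V_j$ upside down, we see that $N_{e_j}$ is also obtained from $S^1\times\partial_+V_j$ by surgery along the dual knot.

For $j=0$ this is a surgery along a null-homotopic circle in $S^1\times S^3$. Since the result is spin, it is $Z$. For $j=1$ the dual knot is the core of the surgery solid torus of $S^3_{-1}(K)$. It is isotopic to a meridian of $K$, so Theorem \ref{thm:Tange} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alpha}]
Choose $j$ with $n_j=1$. The class $c$ is $2k$ times a primitive class of square zero. We can therefore choose an orientation-preserving identification $N_{e_j}=Z$ under which $c=2kx$. Then $\nu_k(r_j)=1$.

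The map $r_j$ acts by $-1$ on $H_1(Z)$, which is generated by the $t$-circle. It sends $x$ to $-x$ and preserves the intersection form, so it also acts by $-1$ on $H^2(Z)$.

On each of $S^1\times S^3$ and $S^2\times S^2$, take the product of reflections of the two factors. We choose the second product to preserve $S$. An equivariant connected sum gives an involution $\sigma$ of $Z$ with the same action on homology as $r_j$. It acts on a neighborhood $S\times D^2$ through $O(3)\times O(2)$, so $\nu_k(\sigma)=0$ by Lemma \ref{lem:stretch}.

Thus $r_j\sigma$ acts trivially on homology and has $\nu_k=1$. If it exchanges the two spin structures, compose it with the Dehn twist along $\{\mathrm{pt}\}\times S^3$. This twist exchanges the spin structures and acts trivially on homology. It is supported away from $S$, so it has $\nu_k=0$.
\end{proof}

\section{Construction of a family over the sphere}\label{sec:family}

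We now pass from $Z$ to $X$ and prove the following.

\begin{proposition}\label{prop:family}
For every sufficiently large odd $k$, there is a smooth $X$-bundle $\XX\to S^2$ with $n(\XX)=1$ for $c=2kx$.
\end{proposition}

Let $U\subset Z$ be the punctured summand $S^1\times S^3$. It is disjoint from a neighborhood of $S$. For a 4-manifold $V$, let $\cE(V)$ be the space of embeddings of $S^1\times D^3$ in its interior. We use the standard embedding $e_*$ along $S^1\times\{\mathrm{pt}\}\subset U$ as the base point. Then
\[
U_{e_*}\cong D^4,\qquad Z_{e_*}\cong X,
\]
and we fix these identifications independently of $k$. Surgery turns a based loop in $\cE(Z)$ into an $X$-bundle over the circle.

\begin{lemma}\label{lem:R}
There is a based loop $R$ in $\cE(Z)$ with the following properties:
\begin{enumerate}
\item it fixes a point of the core circle, and the torus swept out by the cores represents $[S]$;
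\item the associated $X$-bundle over the circle is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Cutting $Z$ along $\{\mathrm{pt}\}\times S^3$ gives the complement of two balls in $X$. The core of $e_*$ becomes an arc joining these balls. Choose a loop of arcs, constant near the ends, which represents $[S]\in\pi_2(X)$. By general position all the arcs can be taken embedded. The framing extends over the loop because $w_2(X)=0$. Regluing gives a loop $R$ satisfying (1).

The two balls and the tubular neighborhood of the arc together form a loop of embeddings $\beta_v\colon D^4\to X$. The manifold $Z_{R(v)}$ is obtained from $X$ by removing $\beta_v(D^4)$ and inserting a fixed copy of $U_{e_*}$ along a fixed identification with $\partial D^4$. A diffeomorphism $U_{e_*}\cong D^4$ extending this identification trivializes the family.
\end{proof}

The next lemma is a simple case of the description of loops of circles due to Dax \cite{Dax} and Budney--Gabai \cite{BG}.

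\begin{lemma}\label{lem:Dax}
Suppose that a based loop in $\cE(Z)$ becomes null-homotopic in the free loop space $LZ$ on passing to the cores. Then it is homotopic in $\cE(Z)$ to a based loop in $\cE(U)$.
\end{lemma}

\begin{proof}
First forget the framings. A generic null-homotopy is a 2-parameter family of immersed circles. They are embedded except at finitely many parameter values, at each of which there is one double point. Our loop is therefore a product of lassos, each encircling one exceptional value.

A lasso consists of an isotopy which brings two strands close together, followed by a rotation of one strand around the other and the reverse isotopy. Extend the isotopy to an ambient one, and pull back the short chord between the strands. We obtain an embedded arc $\xi$ with both ends on the core of $e_*$. The lasso is homotopic to the loop which pushes a finger along $\xi$, swings its tip around a meridian sphere of the core, and retracts it.

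The map $\pi_1(U)\to\pi_1(Z)$ is onto. Hence $\xi$ is homotopic into $U$ relative to its ends. By general position it is isotopic into $U$, with its interior staying disjoint from the core. Each lasso is thus homotopic to a loop of circles in $U$. Finally, lift the resulting homotopy to framed circles.
\end{proof}

A based loop in $\cE(U)$ defines by surgery a $D^4$-bundle over the circle with trivialized boundary. Its monodromy lies in $\pi_0\Diff_\partial(D^4)\cong\pi_0\Diff^+(S^4)$. We use the following result.

\begin{theorem}[Gay \cite{Gay}, Gay--Hartman \cite{GH}]\label{thm:GH}
The monodromies obtained by surgery on based loops in $\cE(S^1\times S^3)$ form a subgroup $G\subset\pi_0\Diff^+(S^4)$ with at most two elements.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:family}]
We begin with choices that do not depend on $k$. Let $f\in G$ be an element which becomes trivial in $\pi_0\Diff(X)$ when extended by the identity. Fix an extension $\XX_f\to D^2$ of its mapping torus, and fix parameters on $\XX_f$ with $\eta=0$ which are stretched along $S$ over $\partial D^2$. There are finitely many such $f$. By Lemma \ref{lem:large}, we can take $k$ to be odd and so large that no $\XX_f$ has a solution for $c=2kx$.

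\emph{Step 1: a family of circles.}
Take $\alpha$ from Proposition \ref{prop:alpha}. It acts trivially on $\pi_1(Z)=\Z$ and preserves the spin structures. After an isotopy, we may therefore assume that $\alpha\circ e_*=e_*$.

Since $\pi_1(Z)=\Z$, the coinvariants of $\pi_2(Z)$ are $H_2(Z)$. It follows from the fibration $LZ\to Z$ that a based loop in $LZ$ at the core of $e_*$ is determined, up to homotopy, by two classes. They are the track of a point in $H_1(Z)$ and the swept torus in $H_2(Z)$. Thus $R$ and $\alpha R$ are homotopic in $LZ$. By Lemma \ref{lem:Dax},
\[
\alpha R\simeq\delta\cdot R\quad\text{in }\cE(Z),
\]
where $\delta$ is a loop in $\cE(U)$ which is null-homotopic in $LZ$.

Consider the $Z$-bundle
\[
\MM=\left([0,1]\times S^1\times Z\right)/\,(0,v,z)\sim(1,v,\alpha(z))
\]
over the torus $T^2$ with coordinates $(u,v)$. Choose a disk $D\subset(0,1)\times S^1$, and put $\Sigma=T^2\setminus\operatorname{int}D$. The homotopy above gives a fiberwise embedding $e$ of $S^1\times D^3$ over $\Sigma$. It equals $R$ along $u=0$ and $\delta$ along $\partial D$. Its cores extend over $D$ as maps, so we have a loop $\gamma_b$ in every fiber of $\MM$.

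\emph{Step 2: the count.}
Let $\mathfrak s$ be the spin structure on $Z$ that extends over the surgery along $e_*$. It is preserved by $\alpha$. Our spin$^c$ structure is $\mathfrak s\otimes\Lambda$ with $c_1(\Lambda)=kx$. The holonomy of the connection on $\Lambda$ along $\gamma_b$ defines a map
\[
h\colon\cM(\MM)\to U(1),
\]
which agrees with $\hol_e$ over $\Sigma$. The domain is a closed 1-manifold, and the mod 2 degree of $h$ does not depend on the parameters.

First use parameters that depend only on $u$. Then $\cM(\MM)$ consists of an odd number of circles in the $v$-direction, because $\nu_k(\alpha)=1$. Along each of them the connection is constant, and the loops $\gamma_b$ sweep out the class $[S]$. So $h$ has degree $\pm k$ on each circle, and its total degree is odd.

Next use parameters that are stretched along $S$ over $D$. Then there are no solutions over $D$. Over $\partial D$ the embedding $e$ lies in $U$, and hence avoids a neighborhood of $S$. Proposition \ref{prop:surgery} now shows that the $X$-bundle $\XX_\Sigma=(\MM|_\Sigma)_e$ satisfies
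\[
n(\XX_\Sigma)=1,
\]
with respect to stretched parameters over $\partial\Sigma$.

\emph{Step 3: closing up.}
By Lemma \ref{lem:R}, the bundle $\XX_\Sigma$ is trivial over the circle $u=0$. The boundary of $\Sigma$ is the commutator of this circle with another one, so the monodromy along $\partial\Sigma$ is trivial in $\pi_0\Diff(X)$. This monodromy is the extension by the identity of the element $f\in G$ defined by $\delta$.

We may therefore attach $\XX_f$ to $\XX_\Sigma$, using a bundle isomorphism which is the identity near $S$. We join the two families of stretched parameters over an annulus, as in Lemma \ref{lem:stretch}. There are no solutions over the annulus or over the attached disk. We obtain a family over $T^2$ with $n=1$.

Finally, cut this family along $u=0$ and attach two copies of a trivial family over a disk. Give the two copies the same generic parameters. Their contributions cancel modulo 2, so the resulting family over $S^2$ has $n=1$.
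\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:SW}]
Statement (1) follows from Lemma \ref{lem:large}. Statement (2) follows from Lemma \ref{lem:stretch}. For (3), take the clutching loop of the family in Proposition \ref{prop:family}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:SW}(1), there is a homomorphism
\[
(\SW_k)_{k\geq1}\colon\pi_1\Diff(X)\to\bigoplus_{k\geq1}\Z .
\]
Its image is free abelian. By Theorem \ref{thm:SW}(3), infinitely many coordinates are non-zero on the image, so it is not finitely generated. Hence it is isomorphic to $\Z^\infty$. Since $\pi_1\Diff(X)$ is abelian, the surjection onto the image splits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \eqref{eq:energy}, a metric of positive scalar curvature admits no solutions with $\eta=0$. Fill a loop of such metrics by a disk of arbitrary metrics, and count the solutions for $c=2kx$ with signs. This defines a homomorphism from the fundamental group in (1) to $\Z$. By Lemma \ref{lem:large}, these homomorphisms together take values in $\bigoplus_k\Z$.

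Let $g_0$ be the product metric. On the loop $f_t^*g_0$ associated with a loop $f_t$ of diffeomorphisms, the count is $\pm\SW_k(f_t)$. So the image is again isomorphic to $\Z^\infty$. This proves (1).

By Moser's theorem, the identity component of $\Diff(X)$ fibers over the space in (2). By Gromov \cite{Gro}, the fiber is homotopy equivalent to $SO(3)\times SO(3)$. The fundamental group in (2) is therefore the quotient of $\pi_1\Diff(X)$ by a finite subgroup, and Theorem \ref{thm:main} applies.
\end{proof}

\appendix
\section{Proof of the surgery formula}\label{app}

Here we prove Proposition \ref{prop:surgery}. We compare both sides with a moduli space on $W$ with a cylindrical end. The estimates and constructions are local on $B$, so we may fix the sign of $c$. We usually omit the point of $B$ from the notation.

Give $Y=S^1\times S^2$ a product metric with round second factor. Give
\[
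C_0=S^1\times D^3,\qquad C_1=D^2\times S^2
\]
metrics of positive scalar curvature which are products near $Y$. Choose metrics on the fibers $W$ which are products near $Y$ and are stretched over $\partial B$. Put
\[
M^i_T=W\cup([0,T]\times Y)\cup C_i,\qquad M_\infty=W\cup([0,\infty)\times Y).
\]
Then $M^0_T\cong M$ and $M^1_T\cong M_e$. The added pieces do not contribute to $s_-$, so the metrics remain stretched over $\partial B$.

The perturbations $\eta$ will be supported in $W$ and will vanish near $\partial B$. There is a closed 2-form $y$ supported in the interior of $W$ with $c\cdot[y]\neq0$. Pairing the curvature with $y$ and using \eqref{eq:F} gives a positive lower bound for $\|F^+_{A^t}\|_{L^2}$ which is independent of $T$. We take $\|\eta\|_{L^2}$ smaller than this bound. Then we have parameters for all $T$, and there are no reducible solutions on $M_\infty$ either.

Let $\ell$ be a smoothing of the function which is $0$ on $W$, is the coordinate on the neck, and is $T$ on $C_i$. Fix $p>4$ and a small $\epsilon>0$. We use the norms $\|e^{\epsilon\ell}\,\cdot\,\|_{L^p_j}$, with $j=1$ on configurations and $j=0$ on the equations. We denote them both by $\|\cdot\|$. Put
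\[
d^*_\epsilon=e^{-2\epsilon\ell}d^*e^{2\epsilon\ell}.
\]

Choose a spin$^c$ connection $A_0$ on $W$ which, near $Y$, is the spin connection of the spin structure extending over $C_1$. Extend it as a spin connection over the neck and both caps. Write $A=A_0+a$. Fix a non-negative bump function $\beta$ on each cap, and define
\[
\cF_T(a,\phi,\tau)=\left(d^*_\epsilon a+i\tau\beta,\ F^+_{A^t}-q(\phi)-i\eta,\ D_A\phi\right),\qquad\tau\in\R .
\]
On $M^0_T$ we add the further component $\int_\gamma a$. The variable $\tau$ and this component are measured with the weight $e^{\epsilon T}$. On $M_\infty$ we define $\cF_\infty$ by the same formula, without $\tau$ and without the further component.

Integrating the first component against $e^{2\epsilon\ell}$ shows that $\tau=0$ at a zero. The condition $d^*_\epsilon a=0$ is a gauge fixing. The gauge transformations that remain form an extension of $H^1(M_e;\Z)$ by the constants $U(1)$. Modulo these, the zeros of $\cF_T$ form $\cM(\MM_e)$ when $i=1$. When $i=0$ they form $\cM(\MM)\cap\hol_e^{-1}(1)$; here we use that $\gamma$ is primitive to reduce the period of $a$ along $\gamma$ to zero.

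Let $\cL_T$ and $\cL_\infty$ be the linearizations at the origin. For small $\epsilon>0$, the corresponding translation-invariant operator on $\R\times Y$ is invertible in the weighted spaces, so $\cL_\infty$ is Fredholm. See \cite{Tau87} and \cite[Chapter 3]{Don}.

\begin{lemma}\label{lem:cap}
Let $\widehat C_i=((-\infty,0]\times Y)\cup C_i$, with weight $e^{\epsilon\ell}$ where $\ell\to-\infty$ along the end. For small $\epsilon>0$, the operator $\cL$ on $\widehat C_i$ is invertible.
\end{lemma}

\begin{proof}
The Dirac operator is invertible without weights, because the scalar curvature is uniformly positive. It remains invertible for small weights.

Suppose that $(a,\tau)$ is in the kernel. As above, $\tau=0$. The form $da$ is closed and anti-self-dual, with exponential growth rate at most $\epsilon$. On the end it is therefore the sum of a translation-invariant harmonic form and an exponentially decaying form. The invariant part vanishes, since $da$ integrates to zero over $S^2$. Stokes' theorem now gives $\int da\wedge da=0$, so $da=0$.

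We have $H^1(C_1)=0$, and on $C_0$ the period of $a$ vanishes. So $a=df$, with $f$ in the same weighted space. The equation $d^*_\epsilon df=0$ implies $a=0$.

An element of the cokernel of $(d^*_\epsilon,d^+)$ consists of a constant and a closed, exponentially decaying self-dual form. The form vanishes, because $H^2(C_i,Y)\to H^2(C_i)$ is zero. The constant is accounted for by $\tau$. On $C_0$, the further component is surjective on the kernel of $(d^*_\epsilon,d^+)$, which is $H^1(C_0;i\R)$.
\end{proof}

\begin{lemma}\label{lem:linear}
Modify $\cL_\infty$ by a zeroth-order term which decays along the end, and by finitely many variables and equations with compactly supported coefficients. Make the same modification of $\cL_T$, cutting off the zeroth-order term on the neck. Call the results $\cL'_\infty$ and $\cL'_T$.

If $\cL'_\infty$ is injective, then $\|v\|\leq C\|\cL'_Tv\|$ for large $T$, with $C$ independent of $T$. If $\cL'_\infty$ is invertible, then so is $\cL'_T$.
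\end{lemma}

\begin{proof}
Let $\chi_T$ decrease from $1$ to $0$ on the middle third of the neck, with derivative $O(1/T)$. Apply the estimate for $\cL'_\infty$ to $\chi_Tv$, and that of Lemma \ref{lem:cap} to $(1-\chi_T)v$. The errors are $o(1)\|v\|$ and can be absorbed. The last statement follows from additivity of the index.
\end{proof}

\begin{lemma}\label{lem:bound}
For small $\epsilon$ and large $T$, every zero of $\cF_T$ or $\cF_\infty$ is gauge equivalent to a zero $w=(a,\phi)$ with $\|w\|\leq C$, where $C$ is independent of $T$.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula and the maximum principle give a uniform bound for $|\phi|$. Outside $W$ we have $s\geq s_0>0$ and $\eta=0$. There,
\[
(\Delta+s_0/2)|\phi|^2\leq0 .
\]
Choose $\kappa>0$ with $8\kappa^2\leq s_0$. The function $\cosh(2\kappa(T-t))/\cosh(2\kappa T)$ of the neck coordinate $t$, extended by a constant over the cap, is a supersolution. On $M_\infty$ use $e^{-2\kappa t}$ instead. We obtain
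\[
|\phi|\leq Ce^{-\kappa\ell}.
\]
Take $\epsilon<\kappa$. The curvature equation then bounds $\|d^+a\|$.

By Stokes' theorem, the kernel of $(d^*_\epsilon,d^+)$ on $M_\infty$ consists of closed forms. It is identified with $H^1(W,Y;i\R)\cong H^1(M_e;i\R)$. It is detected by integration against finitely many closed 3-forms supported in $W$, dual to a basis of $H_1(M_e)$. A gauge transformation makes these integrals of $a$ bounded. Lemma \ref{lem:linear}, applied to the part acting on forms, now bounds $\|a\|$.

Finally, $D_{A_0}\phi=-a\cdot\phi$. The local elliptic estimates, which are uniform in $T$, bound $\|\phi\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surgery}]
Let $\cM_\infty$ be the space of zeros of $\cF_\infty$ over $B$, modulo gauge. By Lemma \ref{lem:cap} and additivity of the index, its expected dimension is zero. It is empty near $\partial B$, by the argument of Lemma \ref{lem:stretch}. All its points are irreducible. The usual transversality argument, with unique continuation, shows that it is regular for a generic small $\eta$ supported in $W$.

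Write $\cF=\cL+Q+\cF(0)$, where $Q$ is quadratic. If $\|w\|\leq C$, then $|w|\leq Ce^{-\epsilon\ell}$. Consequently
\begin{equation}\label{eq:tail}
\left\|Q(w)|_{\{\ell\geq\lambda\}}\right\|\leq Ce^{-\epsilon\lambda}
\end{equation}
for every $\lambda$. Together with Lemma \ref{lem:bound} and the compactness of $L^p_1\to C^0$ on compact sets, this shows that $\cM_\infty$ is compact. It is therefore a finite set.

Let $(b,w)$ represent a point of $\cM_\infty$. Add one compactly supported real linear equation which fixes the $U(1)$-action near $w$. The linearization in the variables $(b,w)$ is then invertible. By Lemma \ref{lem:linear}, the linearization of $\cF_T$ at $(b,\chi_Tw)$ has a uniformly bounded inverse. Moreover $\|\cF_T(b,\chi_Tw)\|\to0$, and the quadratic estimates are uniform in $T$. By the inverse function theorem, for large $T$ there is exactly one zero in a ball of fixed small radius about $(b,\chi_Tw)$. This zero is regular and tends to $(b,w)$. In particular, distinct points of $\cM_\infty$ give gauge inequivalent zeros.

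It remains to exclude other zeros. Let $(b_m,w_m)$ be zeros of $\cF_{T_m}$ with $T_m\to\infty$. By Lemma \ref{lem:bound}, after gauge transformations and passing to a subsequence, they converge uniformly on compact sets to a zero $(b,w)$ of $\cF_\infty$. Put $v_m=w_m-\chi_{T_m}w$. Local convergence and \eqref{eq:tail} give
\[
\|\cL_{T_m}v_m\|\to0 .
\]
Add to $\cL_\infty$ finitely many compactly supported linear functionals which detect its kernel. Their values on $v_m$ tend to zero, so Lemma \ref{lem:linear} gives $\|v_m\|\to0$. Hence, up to gauge, $(b_m,w_m)$ is eventually one of the zeros constructed above.

Thus for large $T$, both $\cM(\MM_e)$ and $\cM(\MM)\cap\hol_e^{-1}(1)$ are regular and are in bijection with $\cM_\infty$. Neither side of the formula depends on the parameters, so the proof is complete.
\end{proof}

\end{document}
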